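\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[The central limit theorem for reducible matrix products]{On the central limit theorem for reducible products of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $g_n$ be a product of $n$ independent, identically distributed invertible
matrices with a finite second logarithmic moment, and let $\lambda_1$ be the top
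Lyapunov exponent. The central limit theorem for $\log\|g_n\|$ is known under
irreducibility hypotheses. We prove that $(\log\|g_n\|-n\lambda_1)/\sqrt n$
converges in law without any such hypothesis, and that the possible limits are
exactly the Brownian last-passage times. The convergence holds jointly for all the
singular values. The proof combines a reduction to blocks of smaller dimension with
a compactness argument that controls the cancellation between blocks.
\end{abstract}

\keywords{Random matrix product, Lyapunov exponent, central limit theorem, invariant subspace, last-passage time}

\subjclass[2020]{60B20, 60F05, 37H15}

\maketitle

\section{Introduction}\label{S:Intro}

Let $\mu$ be a Borel probability measure on $\GL_d(\RR)$, and let $(A_t)_{t\in\ZZ}$
be independent random matrices with law $\mu$. For integers $s\le t$, we write
\[
g_{s,t}:=A_tA_{t-1}\cdots A_{s+1},\qquad g_n:=g_{0,n},
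\]
with $g_{s,s}=I$. We use the Euclidean operator norm, put
$\ell(g):=\log\max\{\|g\|,\|g^{-1}\|\}$, and assume throughout that
\begin{equation}\label{E:moment}
\int\ell(g)^2\,d\mu(g)<\infty.
\end{equation}
Let $\sigma_1(g)\ge\dots\ge\sigma_d(g)$ be the singular values of $g$. By the
theorem of Furstenberg and Kesten \cite{FK60}, applied to exterior powers,
$n^{-1}\log\sigma_k(g_n)$ converges almost surely and in mean to a constant
$\lambda_k$, the $k$-th \emph{Lyapunov exponent}. This law of large numbers holds
whatever the support of $\mu$.

The question of a matching central limit theorem goes back to Bellman \cite{Be54}.
In its basic form, it asks whether
\begin{equation}\label{E:CLT}
\frac{\log\|g_n\|-n\lambda_1}{\sqrt n}
\end{equation}
converges in law, and to what limit. The known answers depend on the semigroup
$\Gamma$ generated by the support of $\mu$. Recall that $\Gamma$ is
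\emph{strongly irreducible} if it permutes no finite non-empty family of non-zero
proper subspaces, and \emph{proximal} if some sequence $\gamma_n/\|\gamma_n\|$, with
$\gamma_n\in\Gamma$, tends to a matrix of rank one.

Gaussian limits were obtained by Furstenberg and Kesten \cite{FK60} for a class of
positive matrices, and by Tutubalin \cite{Tu65} for measures with a density.
Le Page \cite{LP82} and Guivarc'h and Raugi \cite{GR85} treated strongly irreducible
proximal semigroups, assuming an exponential moment. Benoist and Quint \cite{BQ16a}
then proved that strong irreducibility and \eqref{E:moment} suffice. The theory also
extends to completely reducible semigroups (see \cite{BQ16b}), for which the limit of
\eqref{E:CLT} need no longer be Gaussian.

If $\Gamma$ has an invariant subspace with no invariant complement, then less is
known. There are limit theorems for particular groups, such as those of
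Grincevi\v{c}ius \cite{Gr74} for the affine group of the line and of Raugi
\cite{Ra79} for certain solvable Lie groups. Bougerol and Jeulin \cite{BJ02} studied
the corresponding scaling limit for Brownian motion on a symmetric space, viewed as a
solvable group. Irreducibility has also been removed from other parts of the subject,
including the law of large numbers for the spectral radius \cite{AS21} and the
continuity of the exponents \cite{AEV23,Ba26}. But, to our knowledge, the convergence
of \eqref{E:CLT} in general has remained open, even for finitely supported $\mu$.

To state the answer, we need one more definition. Let $\cC$ be a finite non-empty set
of finite non-empty sequences in $\{1,\dots,p\}$. The \emph{last-passage time} of a
bounded path $w=(w^1,\dots,w^p):[0,T]\to\RR^p$ is
\begin{equation}\label{E:Ldef}
L_\cC(w;T):=\max_{(i_1,\dots,i_q)\in\cC}\ \sup_{0=t_0\le\dots\le t_q=T}\
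\sum_{j=1}^q\bigl(w^{i_j}(t_j)-w^{i_j}(t_{j-1})\bigr).
\end{equation}
Functionals of this kind are familiar from queueing theory \cite{GW91}. By a
\emph{Brownian motion} in $\RR^p$ we mean one that starts at $0$, has no drift, and
has an arbitrary, possibly singular, covariance matrix. Our main result is the
following.

\begin{theorem}\label{T:main}
Let $\mu$ be any probability measure on $\GL_d(\RR)$ satisfying \eqref{E:moment}.
Then the random vectors
\[
\Bigl(\frac{\log\sigma_k(g_n)-n\lambda_k}{\sqrt n}\Bigr)_{1\le k\le d}
\]
converge in law. More precisely, there exist a Brownian motion $B$ in some $\RR^p$
and sets $\cC_1,\dots,\cC_d$ as above such that, jointly for $1\le k\le d$,
\[
\frac1{\sqrt n}\sum_{j=1}^k\bigl(\log\sigma_j(g_n)-n\lambda_j\bigr)
\longrightarrow L_{\cC_k}(B;1)\quad\text{in law}.
\]
\end{theorem}

The proof identifies $B$ and the sets $\cC_k$. We shall also see that every
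$L_\cC(B;1)$ is the limit of \eqref{E:CLT} for some $\mu$, so the list of limit laws
for the norm is exact. Complex matrices are covered too, by regarding them as real
matrices of twice the size.

One might try to prove the theorem by putting the matrices in block triangular form
and discarding everything off the diagonal. This preserves the Lyapunov exponents,
but it does not preserve the fluctuations. For instance, if
$A_t=\left(\begin{smallmatrix}a_t&0\\c_t&b_t\end{smallmatrix}\right)$ with $a_t,b_t>0$,
then the lower left entry of $g_n$ is
\[
\sum_{t=1}^n b_n\cdots b_{t+1}\,c_t\,a_{t-1}\cdots a_1 .
\]
When $c_t=1$, this sum behaves like its largest term, and a last-passage time
appears. When $c_t=a_t-b_t$, it telescopes. The difficulty is to decide which
cancellations are forced by the algebra, and to show that all others are improbable.

Our proof has parallels with the method by which Malman, Mashreghi, O'Loughlin and Ransford \cite{MMOR24}
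bounded the Crouzeix ratio of matrices of a fixed size. (Their bound has since been
superseded by proofs of Crouzeix's conjecture \cite{Ji26,LS26}.) They use spectral
idempotents to replace a norm by the largest of the norms of smaller blocks. They
then make a pointwise inequality uniform, by combining upper semicontinuity on a
compact sphere with an induction on dimension. In our setting, the idempotents come
from the algebra generated by $\Gamma$, and the maximum over blocks becomes a maximum
over chains of blocks. Compactness and induction give a uniform bound on the
probability of cancellation. For the individual blocks we rely on \cite{BQ16a}.

The comparison between a product and its blocks occupies \S\ref{S:blocks}, which ends
with the examples that realize all the limit laws. Theorem~\ref{T:main} is deduced in
\S\ref{S:proof}. Some consequences and open questions are collected in
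\S\ref{S:conclusion}.


\section{Block estimates for the norm of a product}\label{S:blocks}

Let $G$ be the Zariski closure of $\Gamma$ in $\GL_d(\RR)$. It is a standard fact
that $G$ is a group, and that its identity component in the Zariski topology is a
closed normal subgroup of finite index (see e.g.\ \cite[Chapter~6]{BQ16b}). We call
$\mu$ \emph{connected} if $G$ is Zariski connected.

Let $\cA$ be the linear span of $G$. It is an algebra of $d\times d$ matrices
containing $I$, and its radical $\cR$ satisfies $\cR^d=0$. By Wedderburn's principal
theorem,
\[
\cA=\cS_1\oplus\dots\oplus\cS_p\oplus\cR
\]
as a vector space, where the $\cS_i$ are simple subalgebras and $\cS_i\cS_j=0$ for
$i\ne j$. Let $e_i$ be the identity element of $\cS_i$. The projections
$\pi_i:\cA\to\cS_i$ are algebra homomorphisms, and $\sum_ie_i=I$. We call the
$\pi_i(g)$ the \emph{blocks} of $g$.

A \emph{chain} is a sequence $(i_1,\dots,i_q)$, with $1\le q\le d$, such that
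\begin{equation}\label{E:chain}
e_{i_q}\cA\,e_{i_{q-1}}\cA\cdots\cA\,e_{i_1}\ne0.
\end{equation}
Every sequence of length one is a chain, and \eqref{E:chain} is preserved when an
entry is deleted or is repeated in place. A similar condition was used by Giambruno
and Zaicev \cite{GZ98} in the theory of polynomial identities.

\subsection{Upper estimate}

The first estimate is deterministic, and it holds whether or not $\mu$ is connected.

\begin{theorem}\label{T:upper}
There is a constant $C$ such that, for all $n\ge1$ and all $A_1,\dots,A_n\in G$,
\[
\log\|g_n\|\le\max\sum_{j=1}^q\log\|\pi_{i_j}(g_{t_{j-1},t_j})\|
+C\Bigl(\log(n+1)+\max_{1\le t\le n}\ell(A_t)\Bigr),
\]
the first maximum being over all chains $(i_1,\dots,i_q)$ and all integers
$0=t_0\le\dots\le t_q=n$.
\end{theorem}

\begin{proof}
Write $A_t=\sum_i\pi_i(A_t)+R_t$ with $R_t\in\cR$, and expand the product. Terms with
$d$ or more factors $R_t$ vanish. Hence $g_n$ is a sum of at most $dp^dn^d$ terms
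\[
\pi_{i_q}(g_{t_{q-1},n})\,R_{t_{q-1}}\,\pi_{i_{q-1}}(g_{t_{q-2},t_{q-1}-1})
\cdots R_{t_1}\,\pi_{i_1}(g_{0,t_1-1}),
\]
where $q\le d$ and $0<t_1<\dots<t_{q-1}\le n$. As $\pi_i(g)=e_i\pi_i(g)e_i$, such a
term is zero unless $(i_1,\dots,i_q)$ is a chain. Also
\[
R_t\,\pi_i(g_{s,t-1})=R_t\,\pi_i(A_t^{-1})\,\pi_i(g_{s,t}),
\]
and $\|R_t\pi_i(A_t^{-1})\|$ is at most a constant times $e^{2\ell(A_t)}$. The result
follows from the triangle inequality.
\end{proof}

\subsection{Lower estimate}

In the other direction, each chain makes its full contribution with high probability.

\begin{theorem}\label{T:lower}
Suppose that $\mu$ is connected. Given $\eta>0$, there exists $K$ such that, for every
chain $(i_1,\dots,i_q)$, every $n$ and all integers $0=t_0\le\dots\le t_q=n$,
\[
\PP\Bigl(\log\|g_n\|\ge\sum_{j=1}^q\log\|\pi_{i_j}(g_{t_{j-1},t_j})\|-K\Bigr)\ge1-\eta.
\]
\end{theorem}

The proof uses three lemmas. The first says that cancellation can always be avoided
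by inserting bounded factors. For irreducible semigroups, such insertions are a
well-known device; see \cite{AMS95}. Given $h=(h_1,\dots,h_q)\in\cA^q$, define a
multilinear map on $\cA^{q-1}$ by
\[
T_h(a_1,\dots,a_{q-1}):=h_qa_{q-1}h_{q-1}\cdots a_1h_1,
\]
and let $\|T_h\|$ be its norm. If $q=1$, then $T_h$ is just $h_1$.

\begin{lemma}\label{L:insert}
There exists $c>0$ such that, for every chain $(i_1,\dots,i_q)$,
\[
\|T_h\|\ge c\prod_{j=1}^q\|\pi_{i_j}(h_j)\|\qquad(h\in\cA^q).
\]
\end{lemma}

\begin{proof}
There are finitely many chains, so we may fix one. By homogeneity, we may suppose
that $\|\pi_{i_j}(h_j)\|=1$ for all $j$. Note that this gives no bound on $\|h_j\|$.

Fix a basis $(b_{il})_l$ of each $\cS_i$. If $x\in\cS_i$ has norm one, then the
linear map $(c_l)_l\mapsto\sum_lb_{il}xc_l$, where $c_l\in\cS_i$, is onto $\cS_i$,
because its range is a non-zero two-sided ideal. This map depends continuously on
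$x$, and the unit sphere of $\cS_i$ is compact. So $e_i$ has a preimage whose norm is
bounded independently of $x$. Taking $x=\pi_{i_j}(h_j)$, we obtain
$c_{jl}\in\cS_{i_j}$, bounded independently of $h$, such that
\begin{equation}\label{E:unit}
\sum_lb_{i_jl}\,h_j\,c_{jl}=e_{i_j}+y_j,
\qquad y_j\in\cN_j:=e_{i_j}\cR e_{i_j}.
\end{equation}

We now eliminate the $y_j$. Put $\cN_j^0:=\RR e_{i_j}$, and consider the tuples of
integers $\alpha_j\ge0$ for which
\[
\cN_q^{\alpha_q}\cA\,\cN_{q-1}^{\alpha_{q-1}}\cA\cdots\cA\,\cN_1^{\alpha_1}\ne0.
\]
By \eqref{E:chain}, the zero tuple is one of them. Since $\cR$ is nilpotent, there is
one for which $\sum_j\alpha_j$ is maximal. For this tuple, choose
$z_j\in\cN_j^{\alpha_j}$ and $a_j\in\cA$, independently of $h$, such that
$z:=z_qa_{q-1}z_{q-1}\cdots a_1z_1\ne0$. We have $z_je_{i_j}=z_j$ and
$z_jy_j\in\cN_j^{\alpha_j+1}$. By maximality, therefore,
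\[
z=z_q(e_{i_q}+y_q)\,a_{q-1}\,z_{q-1}(e_{i_{q-1}}+y_{q-1})\cdots a_1\,z_1(e_{i_1}+y_1).
\]
Substituting \eqref{E:unit}, we express $z$ as a sum of a fixed number of terms
$a'_qT_h(a'_1,\dots,a'_{q-1})a'_0$, where the $a'_j\in\cA$ are bounded independently
of $h$. Thus $\|z\|\le C\|T_h\|$, with $C$ independent of $h$.
\end{proof}

Next we show that random factors do nearly as well as the best ones. Let $E$ be a
finite-dimensional $\cA$-module. We shall use the following observation twice.

\begin{itemize}
\item[$(*)$] If $\mu$ is connected, then every finite family of subspaces of $E$ that
is permuted by $\mu$-almost every $g$ consists of submodules.
\end{itemize}
Indeed, the elements of $G$ that permute the family form a Zariski closed subgroup.
It contains the support of $\mu$, so it equals $G$. The stabilizer of each member is
then a closed subgroup of finite index, so it too equals $G$.

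We write $[W]$ for the set of lines in a subspace $W$ of $E$. A probability measure
$\nu$ on $[E]$ is \emph{stationary} if $\mu*\nu=\nu$. The next lemma is a form of a
classical argument of Furstenberg \cite{Fu63}.

\begin{lemma}\label{L:induction}
Suppose that $\mu$ is connected, and let $\nu$ be a stationary measure on $[E]$. If a
subspace $W$ of $E$ contains no non-zero submodule, then $\nu([W])=0$.
\end{lemma}

\begin{proof}
The class of such subspaces is stable under the action of $G$ and under passing to
subspaces. We use induction on $j=\dim W$, the case $j=0$ being trivial. If the
result holds in dimensions less than $j$, then $\nu([W]\cap[W'])=0$ for any two
distinct $j$-dimensional members of the class. So, for each $b>0$, only finitely many
of these members have mass at least $b$. If one of them has positive mass, then there
is a largest mass $b$, attained on a finite non-empty family $\cF$. For $W\in\cF$,
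\[
b=\nu([W])=\int\nu([g^{-1}W])\,d\mu(g),
\]
and the integrand is at most $b$. Hence $\mu$-almost every $g$ permutes $\cF$. By
$(*)$, the members of $\cF$ are submodules, a contradiction.
\end{proof}

Compactness turns this qualitative statement into a uniform estimate. Set
\[
\mu_m:=\frac1m\sum_{l=0}^{m-1}\mu^{*l}.
\]

\begin{lemma}\label{L:compact}
Suppose that $\mu$ is connected. Given $\eta>0$, there exist $m\ge1$ and $\epsilon>0$
such that, for every linear map $T$ from $\cA$ to a normed space,
\[
\mu_m\bigl\{u:\|Tu\|<\epsilon\|T\|\bigr\}\le\eta.
\]
\end{lemma}

\begin{remark}
The averaging is needed: the statement can fail with $\mu^{*m}$ in place of $\mu_m$,
for example when $\mu$ is a point mass.
\end{remark}

\begin{proof}
Choose a unit vector $a\in\cA$ with $\|Ta\|=\|T\|$, and compose $T$ with a norming
functional for $Ta$. This reduces us to the case where $T$ is a functional
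$f\in\cA^*$ of norm one.

Suppose that the lemma fails for some $\eta$, and fix $m$. Then there are unit
functionals $f_{m,j}$ with $\mu_m\{|f_{m,j}|<1/j\}>\eta$ for all $j\ge1$. Along a
subsequence, they converge to a unit functional $f_m$. By Fatou's lemma,
\begin{equation}\label{E:zero}
\mu_m\{u:f_m(u)=0\}\ge\eta.
\end{equation}

Make $E:=\cA^*$ into an $\cA$-module by setting $(u\cdot f)(a):=f(au)$, and let
$W:=\{f\in E:f(I)=0\}$. Thus $u\cdot f\in W$ if and only if $f(u)=0$. In particular,
$W$ contains no non-zero submodule. Let $\nu_m$ be the law of the line through
$u\cdot f_m$, where $u$ has law $\mu_m$. By \eqref{E:zero}, we have
$\nu_m([W])\ge\eta$. Also $\mu*\nu_m-\nu_m$ has total variation at most $2/m$.

As $[E]$ is compact, a subsequence of $(\nu_m)$ converges weakly to a probability
measure $\nu$, which is therefore stationary. The mass of a closed set is upper
semicontinuous under weak convergence, so $\nu([W])\ge\eta$. This contradicts
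Lemma~\ref{L:induction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:lower}]
Take $m$ and $\epsilon$ from Lemma~\ref{L:compact}, with $\eta/d$ in place of $\eta$.
Let $m_1,\dots,m_{q-1}$ be uniformly distributed on $\{0,\dots,m-1\}$, independent of
each other and of $(A_t)$. Put $r_0:=0$ and $r_j:=m_1+\dots+m_j$, and define
\[
h_j:=g_{t_{j-1}+r_{j-1},\,t_j+r_{j-1}}\quad(1\le j\le q),\qquad
u_j:=g_{t_j+r_{j-1},\,t_j+r_j}\quad(1\le j<q).
\]
Then $T_h(u_1,\dots,u_{q-1})=g_{n+r_{q-1}}$. Given $m_1,\dots,m_{q-1}$, the $h_j$ and
$u_j$ are independent, with laws $\mu^{*(t_j-t_{j-1})}$ and $\mu^{*m_j}$. It follows
that they are also independent unconditionally, and that each $u_j$ has law $\mu_m$.

Condition on $h$, and substitute $u_1,\dots,u_{q-1}$ into $T_h$ one at a time. At each
step Lemma~\ref{L:compact} applies, the normed space being that of the multilinear
maps in the remaining variables. Together with Lemma~\ref{L:insert}, this shows that,
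with probability at least $1-(q-1)\eta/d$,
\begin{equation}\label{E:shifted}
\|g_{n+r_{q-1}}\|\ge\epsilon^{q-1}\|T_h\|\ge c\,\epsilon^{q-1}\prod_{j=1}^q\|\pi_{i_j}(h_j)\|.
\end{equation}

It remains to undo the shifts. Let
$Z:=\sum_{j=0}^q\sum_{t=t_j+1}^{t_j+dm}\ell(A_t)$. Then
$\log\|g_{n+r_{q-1}}\|\le\log\|g_n\|+Z$. Moreover, the identity
\[
g_{t_{j-1},t_j}=(g_{t_j,\,t_j+r_{j-1}})^{-1}\,h_j\,g_{t_{j-1},\,t_{j-1}+r_{j-1}}
\]
gives
\[
\log\|\pi_{i_j}(g_{t_{j-1},t_j})\|\le\log\|\pi_{i_j}(h_j)\|+Z+C,
\]
where $C$ depends only on the norms of the maps $\pi_i$. Finally,
$\EE Z\le(d+1)dm\,\EE\ell(A_1)$. By Markov's inequality, outside an event of
probability at most $\eta/d$, the variable $Z$ is bounded by a constant independent
of $n$ and the $t_j$. Inserting these bounds in \eqref{E:shifted} completes the proof.
\end{proof}

\subsection{Examples}

For matrices with non-negative entries there is no cancellation, and we can compute
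directly. This is enough to produce every limit law allowed by Theorem~\ref{T:main}.

\begin{proposition}\label{P:examples}
Let $B$ be a Brownian motion in $\RR^p$, and let $\cC$ be as in \eqref{E:Ldef}. Then,
for some $d$, there is a finitely supported $\mu$ on $\GL_d(\RR)$ such that
$\lambda_1=0$ and $n^{-1/2}\log\|g_n\|\to L_\cC(B;1)$ in law.
\end{proposition}

\begin{proof}
Let $\xi_1,\xi_2,\dots$ be independent copies of a centred random vector that takes
finitely many values and has the same covariance as $B(1)$. A suitable linear image
of a vector of random signs will do. Put $S(t):=\sum_{1\le u\le t}\xi_u$. To each
$(i_1,\dots,i_q)\in\cC$ associate the $q\times q$ matrix with diagonal entries
$\exp\xi_t^{i_1},\dots,\exp\xi_t^{i_q}$, with ones just below the diagonal, and with
zeros elsewhere. Let $A_t$ be the direct sum of these matrices.

For $a\le b$, the $(b,a)$ entry of the corresponding summand of $g_n$ is a sum of at
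most $n^q$ positive terms, indexed by the times $0<t_a<\dots<t_{b-1}\le n$ at which a
subdiagonal entry is used. Put $t_j:=0$ for $j<a$ and $t_j:=n$ for $j\ge b$. Since
the $\xi_t$ are bounded, the logarithm of the term is
\[
\sum_{j=1}^q\bigl(S^{i_j}(t_j)-S^{i_j}(t_{j-1})\bigr)+O(1).
\]
Conversely, if $n\ge q$, then any integers $0\le t_1\le\dots\le t_{q-1}\le n$ can be
made strictly increasing in $[1,n]$ by moving each of them by at most $q$. Hence
$\log\|g_n\|=L_\cC(S;n)+O(\log n)$, and Donsker's theorem gives the result.
\end{proof}


\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

The estimates of \S\ref{S:blocks} reduce the problem to the joint behaviour of the
blocks over all subintervals of $[0,n]$. When $\mu$ is connected, the blocks are
strongly irreducible, and we approximate their logarithmic norms by martingales. A
general $\mu$ is then handled by watching the product at the times when it returns to
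the identity component.

We write $X_n=o_P(c_n)$ if $X_n/c_n\to0$ in probability, and $X_n=O_P(c_n)$ if the
laws of $X_n/c_n$ are tight. If $Z_1,Z_2,\dots$ are identically distributed and
square-integrable, then $\EE\max_{t\le n}Z_t^2=o(n)$, and in particular
\begin{equation}\label{E:max}
\max_{1\le t\le n}|Z_t|=o_P(\sqrt n).
\end{equation}

Given any two-sided independent, identically distributed sequence $(A_t)$, a
\emph{stationary martingale} is a process $M(t)=\sum_{1\le u\le t}D_u$, defined for
real $t\ge0$, where $D_u=D(A_u,A_{u-1},\dots)$ is square-integrable, possibly
vector-valued, and $\EE(D_u\mid A_{u-1},A_{u-2},\dots)=0$. By the ergodic theorem and
the invariance principle for martingales \cite[Theorem~7.1.4]{EK86}, the paths
$M(n\,\cdot)/\sqrt n$ converge in law to a Brownian motion with covariance
$\EE(D_1D_1^{\mathsf T})$. Consequently, the quantities
\[
\omega_n(\delta):=\sup\bigl\{|M(t)-M(s)|:0\le s\le t\le n,\ t-s\le\delta n\bigr\}
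\]
satisfy $\omega_n(1)=O_P(\sqrt n)$ and
\begin{equation}\label{E:modulus}
\lim_{\delta\to0}\limsup_{n\to\infty}\PP\bigl(\omega_n(\delta)>\epsilon\sqrt n\bigr)=0
\qquad(\epsilon>0).
\end{equation}

Let $\chi_i:=\lim_nn^{-1}\EE\log\|\pi_i(g_n)\|$. We call $i$ \emph{dominant} if
$\chi_i=\max_j\chi_j$. Here is the result for connected measures. In it, and below,
maxima over $s$ and $t$ are taken over integers.

\begin{theorem}\label{T:connected}
Suppose that $\mu$ is connected, and let $\cC$ be the set of chains all of whose
entries are dominant. Then there is a stationary martingale $M$ in $\RR^p$ such that
\begin{equation}\label{E:approx}
\log\|g_n\|-n\lambda_1=L_\cC(M;n)+o_P(\sqrt n).
\end{equation}
Furthermore,
\begin{equation}\label{E:tight}
\max_{0\le s\le t\le n}\bigl(\log\|g_{s,t}\|-(t-s)\lambda_1\bigr)=O_P(\sqrt n).
\end{equation}
\end{theorem}

Two further lemmas are needed. One of them lets us neglect anything that has a
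negative drift.

\begin{lemma}\label{L:drift}
If $M$ is a real-valued stationary martingale and $\gamma>0$, then
\[
\max_{0\le s\le t\le n}\bigl(M(t)-M(s)-\gamma(t-s)\bigr)=o_P(\sqrt n).
\]
\end{lemma}

\begin{proof}
The maximum is non-negative. For each $\delta>0$, it is at most the larger of
$\omega_n(\delta)$ and $\omega_n(1)-\gamma\delta n$. The second of these is negative
with probability tending to one. Now apply \eqref{E:modulus}.
\end{proof}

The other lemma treats a single block, uniformly over subintervals. It rests on the
following known results, in which \eqref{E:moment} is assumed and lines are
represented by unit vectors.

\begin{itemize}
\item[(a)] If $\Gamma$ is strongly irreducible, then there exist $k\ge1$ and a
strongly irreducible proximal representation $\rho$ of $\Gamma$, a subquotient of
$\wedge^k\RR^d$, such that $\log\|\rho(g)\|-k\log\|g\|$ is bounded on $\Gamma$
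\cite[Lemma~4.36]{BQ16b}.
\item[(b)] If $\Gamma$ is strongly irreducible and proximal, then there is a
continuous function $\psi$ on $[\RR^d]$ such that
$\EE\bigl(\log|A_1x|+\psi(A_1x)\bigr)=\lambda_1+\psi(x)$ for all $x\in[\RR^d]$
\cite[Theorem~4.9]{BQ16a}.
\item[(c)] Under the hypotheses of (b), there are random lines
$x_t=x(A_t,A_{t-1},\dots)$ such that $A_t$ maps $x_{t-1}$ to $x_t$ almost surely, and
$\lambda_1>\lambda_2$ if $d\ge2$. See \cite{GR85} or \cite[Chapter~III]{BL85}.
\end{itemize}

\begin{lemma}\label{L:block}
If $\Gamma$ is strongly irreducible, then there is a real-valued stationary
martingale $M$ such that
\[
\max_{0\le s\le t\le n}\Bigl|\log\|g_{s,t}\|-(t-s)\lambda_1-\bigl(M(t)-M(s)\bigr)\Bigr|=o_P(\sqrt n).
\]
\end{lemma}

\begin{proof}
By (a), we may suppose that $\Gamma$ is proximal. If $d=1$, take
$D_t:=\log|A_t|-\lambda_1$. Suppose that $d\ge2$, take $\psi$ and $x_t$ from (b) and
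(c), and put $a_{s,t}:=|g_{s,t}x_s|$. Then $a_{s,t}=a_{s,u}a_{u,t}$ for $s\le u\le t$.
By (b), the variables
\[
D_t:=\log a_{t-1,t}+\psi(x_t)-\psi(x_{t-1})-\lambda_1
\]
are the increments of a stationary martingale $M$, and
\[
\bigl|\log a_{s,t}-(t-s)\lambda_1-(M(t)-M(s))\bigr|\le2\|\psi\|_\infty.
\]
So it suffices to compare $\|g_{s,t}\|$ with $a_{s,t}$.

Let $P_t$ be the orthogonal projection onto $x_t^\perp$. Then
$P_tA_t=P_tA_tP_{t-1}$, so the numbers $Q_{s,t}:=\|P_tg_{s,t}\|/a_{s,t}$ satisfy
$Q_{s,t}\le Q_{s,u}Q_{u,t}$. Also $Q_{s,s}=1$ and $Q_{t-1,t}\le e^{2\ell(A_t)}$.
Summing the successive differences of $u\mapsto g_{u,t}P_ug_{s,u}$ gives
\[
g_{s,t}=g_{s,t}(I-P_s)+P_tg_{s,t}+\sum_{u=s+1}^tg_{u,t}(I-P_u)A_uP_{u-1}g_{s,u-1}.
\]
As $\|g_{u,t}(I-P_u)\|=a_{u,t}$, it follows that
\[
1\le\frac{\|g_{s,t}\|}{a_{s,t}}\le1+Q_{s,t}+\sum_{u=s+1}^te^{2\ell(A_u)}Q_{s,u-1}.
\]
In view of \eqref{E:max}, we need only prove that
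\begin{equation}\label{E:Q}
\max_{0\le s\le t\le n}\log Q_{s,t}=o_P(\sqrt n).
\end{equation}

For every vector $v$, we have $a_{s,t}|P_tg_{s,t}v|=|g_{s,t}x_s\wedge g_{s,t}v|$.
Hence $Q_{s,t}\le\|\wedge^2g_{s,t}\|/a_{s,t}^2$. Given $m\ge1$, put
\[
\xi_j:=\log\|\wedge^2g_{(j-1)m,jm}\|-2\log a_{(j-1)m,jm},
\]
and let $\bar\xi_j$ be the conditional expectation of $\xi_j$ given
$(A_t)_{t\le(j-1)m}$. By (b),
\[
\bar\xi_j\le\EE\log\|\wedge^2g_m\|-2m\lambda_1+4\|\psi\|_\infty
=m(\lambda_2-\lambda_1)+o(m).
\]
So, by (c), we can fix $m$ such that $\bar\xi_j\le-1$. The variables
$\xi_j-\bar\xi_j$ are the increments of a stationary martingale $M'$, relative to the
sequence of consecutive $m$-tuples of the $A_t$. Every integer interval $(s,t]$
consists of consecutive intervals $((j-1)m,jm]$ and at most $2m$ other points.
Therefore the left side of \eqref{E:Q} is at most
\[
\max_{0\le i\le j\le n}\bigl(M'(j)-M'(i)-(j-i)\bigr)+4m\max_{1\le t\le n}\ell(A_t).
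\]
By Lemma~\ref{L:drift} and \eqref{E:max}, this is $o_P(\sqrt n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:connected}]
Let $V_i$ be a simple $\cS_i$-module, regarded as an $\cA$-module through $\pi_i$, and
give it a Euclidean norm. By $(*)$, the action of $\Gamma$ on $V_i$ is strongly
irreducible. As $\cS_i$ acts faithfully on $V_i$, the operator norm of $a\in\cA$ on
$V_i$ is comparable to $\|\pi_i(a)\|$. In particular, the image of $\mu$ in
$\GL(V_i)$ satisfies \eqref{E:moment}, and its top exponent is $\chi_i$.
Lemma~\ref{L:block} gives a stationary martingale $M^i$ such that
\begin{equation}\label{E:blocks}
\log\|\pi_i(g_{s,t})\|=(t-s)\chi_i+M^i(t)-M^i(s)+o_P(\sqrt n),
\end{equation}
uniformly for $0\le s\le t\le n$. Since the $A_t$ are independent, each $M^i$ is also
a stationary martingale relative to $(A_t)$ itself. Put $M:=(M^1,\dots,M^p)$ and
$\chi:=\max_i\chi_i$. It is enough to prove \eqref{E:approx} and \eqref{E:tight} with
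$\chi$ in place of $\lambda_1$, since the first of these then forces $\chi=\lambda_1$.

Applying Theorem~\ref{T:upper} to $g_{s,t}$, and using \eqref{E:max} and
\eqref{E:blocks}, we get
\[
\max_{0\le s\le t\le n}\bigl(\log\|g_{s,t}\|-(t-s)\chi\bigr)\le d\,\omega_n(1)+o_P(\sqrt n).
\]
This proves \eqref{E:tight}. In the same way,
\begin{multline*}
\log\|g_n\|-n\chi\\
\le\max\sum_{j=1}^q\Bigl(M^{i_j}(t_j)-M^{i_j}(t_{j-1})-(\chi-\chi_{i_j})(t_j-t_{j-1})\Bigr)+o_P(\sqrt n),
\end{multline*}
where the maximum is over all chains and times. If $i$ is not dominant and $i'$ is
dominant, then Lemma~\ref{L:drift}, applied to $M^i-M^{i'}$, shows that
\[
M^i(t)-M^i(s)-(\chi-\chi_i)(t-s)\le M^{i'}(t)-M^{i'}(s)+o_P(\sqrt n),
\]
uniformly in $s$ and $t$. At a cost of $o_P(\sqrt n)$, we may therefore replace each
maximal run of non-dominant entries in a chain by copies of an adjacent dominant
entry. If the chain has no dominant entry, we replace all its entries by a single
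dominant index. In both cases the new sequence belongs to $\cC$, because
\eqref{E:chain} is preserved by deletions and repetitions. Hence
\[
\log\|g_n\|-n\chi\le L_\cC(M;n)+o_P(\sqrt n).
\]

For the reverse inequality, fix $N\ge1$. Let $L_n^N$ be defined like $L_\cC(M;n)$,
but with the times restricted to the grid $\{\lfloor nr/N\rfloor:0\le r\le N\}$, where
$r$ is an integer. The number of choices of chain and times is now bounded
independently of $n$. So Theorem~\ref{T:lower} and \eqref{E:blocks} give
\[
\log\|g_n\|-n\chi\ge L_n^N-o_P(\sqrt n).
\]
Rounding times down to the grid, we see that
$L_\cC(M;n)\le L_n^N+2d\,\omega_n(2/N)$ for $n\ge N$. Letting $n\to\infty$ and then
$N\to\infty$, and using \eqref{E:modulus}, we obtain \eqref{E:approx}.
\end{proof}

It remains to remove the connectedness assumption and to bring in the other singular
values.

\begin{proof}[Proof of Theorem~\ref{T:main}]
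Put $\Lambda_k:=\lambda_1+\dots+\lambda_k$, and define
\[
X^k_{s,t}:=\log\|\wedge^kg_{s,t}\|-(t-s)\Lambda_k,
\qquad
\hat A_t:=\bigoplus_{k=1}^de^{-\Lambda_k}\wedge^kA_t.
\]
As $\|\wedge^kg\|=\sigma_1(g)\cdots\sigma_k(g)$, our task is to find the joint limit
of the variables $X^k_{0,n}/\sqrt n$. Note that $X^k_{s,t}$ is the logarithm of the
norm of the $k$-th summand of $\hat g_{s,t}:=\hat A_t\cdots\hat A_{s+1}$. In
particular, $X^k_{s,t}\le X^k_{s,u}+X^k_{u,t}$.

Let $\hat\Gamma$ be the semigroup generated by the support of the law of $\hat A_1$,
let $H$ be its Zariski closure, and let $H^0$ be the identity component of $H$. Let
$0=\tau_0<\tau_1<\cdots$ be the successive times $n$ at which $\hat g_{0,n}\in H^0$.
They are the return times of a random walk on the finite group $H/H^0$, so
$\PP(\tau_1\ge t)$ decays exponentially. The pairs
\[
A'_j:=\hat g_{\tau_{j-1},\tau_j},\qquad
Z_j:=\sum_{\tau_{j-1}<t\le\tau_j}\ell(\hat A_t)\qquad(j\ge1)
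\]
are independent and identically distributed. We extend $(A'_j)$ to a two-sided
sequence by adding independent copies. Since $\{\tau_1\ge t\}$ is independent of
$\hat A_t$,
\[
\|\ell(A_1')\|_{L^2}\le\|Z_1\|_{L^2}
\le\|\ell(\hat A_1)\|_{L^2}\sum_{t\ge1}\PP(\tau_1\ge t)^{1/2}<\infty.
\]

The cosets of $H^0$ are open in $H$, in both the Zariski and the usual topology. So
every word in the support of $\hat A_1$ that returns to $H^0$ for the first time at
its last letter has its product in the support of $A'_1$. These products generate
$\hat\Gamma\cap H^0$, which is Zariski dense in $H^0$. Thus the law of $A'_1$ is
connected. So is the law of its $k$-th summand, since the closure of a continuous
image of a connected set is connected. The top exponent of that summand is
$\lim_jX^k_{0,\tau_j}/j=0$.

We may therefore apply Theorem~\ref{T:connected} to each of the $d$ summands. Collect
the resulting martingales into a single stationary martingale $M$ relative to
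$(A'_j)$, using disjoint sets of coordinates for different $k$. We obtain sets $\cC_k$
such that
\begin{equation}\label{E:induced}
X^k_{0,\tau_j}=L_{\cC_k}(M;j)+o_P(\sqrt j),
\qquad
\max_{0\le a\le b\le j}X^k_{\tau_a,\tau_b}=O_P(\sqrt j).
\end{equation}

Now we return to the original time. Let $\kappa:=\EE\tau_1$ and
$j_\pm:=\lfloor n/\kappa\pm n^{2/3}\rfloor$. By Chebyshev's inequality,
$\tau_{j_-}\le n\le\tau_{j_+}$ with probability tending to one. On this event,
subadditivity gives
\begin{equation}\label{E:sandwich}
X^k_{0,\tau_{j_+}}-Y_n\le X^k_{0,n}\le X^k_{0,\tau_{j_-}}+Y_n,
\qquad Y_n:=\max_{\tau_{j_-}\le s\le t\le\tau_{j_+}}X^k_{s,t}.
\end{equation}
Each interval $(s,t]$ consists of consecutive intervals $(\tau_{j-1},\tau_j]$ and
parts of at most two others. Hence
\[
0\le Y_n\le\max_{j_-\le a\le b\le j_+}X^k_{\tau_a,\tau_b}+2\max_{j_-<j\le j_+}Z_j=O_P(n^{1/3}),
\]
by stationarity, \eqref{E:max} and the second part of \eqref{E:induced}.

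If $T\le T'$, then $|L_{\cC_k}(M;T')-L_{\cC_k}(M;T)|$ is at most a constant times the
oscillation of $M$ on $[T,T']$. To see this, replace each $t_j$ by $\min\{t_j,T\}$ in
one direction, and move the final time from $T$ to $T'$ in the other. By
\eqref{E:modulus}, it follows that
$L_{\cC_k}(M;j_\pm)=L_{\cC_k}(M;n/\kappa)+o_P(\sqrt n)$. Combining this with
\eqref{E:induced} and \eqref{E:sandwich}, we obtain
\[
\frac{X^k_{0,n}}{\sqrt n}=L_{\cC_k}(w_n;1)+o_P(1),
\qquad w_n(t):=\frac{M(nt/\kappa)}{\sqrt n}.
\]
The paths $w_n$ converge in law to a Brownian motion $B$, which has continuous paths,
and the functionals $L_{\cC_k}(\,\cdot\,;1)$ are Lipschitz for the uniform norm. The
theorem now follows from the continuous mapping theorem.
\end{proof}


\section{Concluding remarks and questions}\label{S:conclusion}

(1) It is easy to tell when the classical conclusion holds. We have
$L_\cC(B;1)\ge B^i(1)$ for every index $i$ occurring in $\cC$. If all these $B^i$
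coincide, then $L_\cC(B;1)$ is a centred Gaussian variable. Otherwise its mean is
strictly positive.

(2) Suppose that $\lambda_k>\lambda_{k+1}$ or $k=d$. Then the top exponent of the
$k$-th summand of $A'_1$ is simple. The exponents of a block triangular product are
those of its diagonal blocks (see \cite{FK83}), so there is only one dominant index
$i$, and $L_{\cC_k}(B;1)=B^i(1)$. This has a geometric consequence. Let
$\Delta(g):=(\sum_k\log^2\sigma_k(g))^{1/2}$ be the distance by which $g$ moves the
base point of the symmetric space $\GL_d(\RR)/O(d)$. If
$\lambda:=(\lambda_1,\dots,\lambda_d)\ne0$, then Theorem~\ref{T:main}, a first-order
expansion and summation by parts give
\[
\frac{\Delta(g_n)-n|\lambda|}{\sqrt n}\longrightarrow
\frac1{|\lambda|}\sum_{k=1}^d(\lambda_k-\lambda_{k+1})L_{\cC_k}(B;1)
\quad\text{in law},
\]
where $\lambda_{d+1}:=0$. So, whenever the rate of escape is positive, the distance
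has Gaussian (possibly degenerate) fluctuations, with no hypothesis on $\Gamma$.

(3) Suppose that $G$ is the group of all invertible lower triangular matrices, and
that the logarithms of the moduli of the diagonal entries of $A_1$ are uncorrelated,
with equal means and unit variances. Then $\mu$ is connected, all indices are
dominant, the chains are the non-decreasing sequences, and Theorem~\ref{T:connected}
leads to a standard Brownian motion in $\RR^d$. By the identity of Baryshnikov
\cite{Ba01} and Gravner, Tracy and Widom \cite{GTW01}, the limit of \eqref{E:CLT} is
the largest eigenvalue of a $d\times d$ matrix from the Gaussian unitary ensemble.
This holds regardless of the signs of the off-diagonal entries and of their
dependence on the diagonal.

(4) Condition \eqref{E:moment} cannot be weakened in general, as the case $d=1$ shows.
What are the limit laws when $\ell(A_1)$ lies in the domain of attraction of a
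non-Gaussian stable law? The term $\max_t\ell(A_t)$ in Theorem~\ref{T:upper} is then
no longer negligible, so a single off-diagonal entry can affect the answer.

(5) Our proof gives no rate of convergence, because Lemma~\ref{L:compact} comes from
compactness. Is there a Berry--Esseen estimate in Theorem~\ref{T:main} for every
compactly supported $\mu$? Unipotent matrices show that an error of order
$(\log n)/\sqrt n$ in the L\'evy metric must be allowed.

\end{document}
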